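\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{Defi}{Definition}

\newcommand{\cat}[1]{\mathbf{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fc}{\mathfrak c}
\newcommand{\lra}{\longrightarrow}
\newcommand{\limone}{\mathop{\mathrm{lim}^1}\nolimits}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Conv}{Conv}
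\DeclareMathOperator{\Gra}{Gra}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\cosk}{cosk}
\DeclareMathOperator{\dir}{dir}

\begin{document}

\title{The periodic table of $n$-categories in the limit:\\ exotic little cubes operads}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Row $k$ of the Periodic Table lists, for each finite $n$, the $n$-categories with an action of the little cubes operad $E_k$. We ask whether these entries determine the operad, and hence the notion of $k$-tuply monoidal $\omega$-category. We prove that they do so if and only if $k\not\equiv 3 \pmod 4$. For $k\equiv 3\pmod 4$ there are uncountably many inequivalent operads that have the same algebras as $E_k$ in $n$-categories for every finite $n$. Each is equivalent to $E_k$ in every bounded range of arities, and each becomes $E_{k+1}$ after tensoring with $E_1$. We also show that for every $k\geq 5$ the automorphism space of $E_k$ has an uncountable homotopy group. The main tool is an invariant that assigns to an automorphism of $E_k$ a stable map from $\CP^\infty$ to $S^{k-1}$.
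\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The Periodic Table of Baez and Dolan \cite{BD} records what is left of a weak $(n+k)$-category that has a single cell in each dimension below $k$. After re-indexing the cells one finds an $n$-category carrying $k$ interacting multiplications, called a $k$-tuply monoidal $n$-category. We place it in row $k$ and column $n$, as in Figure~\ref{table}. One purpose of the Table is extrapolation: from the entries that can be written out, one hopes to see what the structure should be in higher dimensions.

\begin{figure}[h]
\caption{The first rows of the Periodic Table}\label{table}
\begin{center}
\begin{tabular}{|l|llll|c|}\hline
 & $n=0$ & $n=1$ & $n=2$ & $\cdots$ & $n=\omega$ determined?\\ \hline
$k=1$ & monoid & monoidal & monoidal & $\cdots$ & yes\\
$k=2$ & commutative & braided & braided & $\cdots$ & yes\\
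$k=3$ & commutative & symmetric & sylleptic & $\cdots$ & no\\
$k=4$ & commutative & symmetric & symmetric & $\cdots$ & yes\\ \hline
\end{tabular}
\end{center}
\end{figure}

Cheng and Gurski \cite{CG1,CG2} worked out the entries that come from categories, bicategories and tricategories. They found that producing the expected structure on each object is much easier than comparing totalities, and that a pattern seen in one dimension may fail in the next. They recommended defining $k$-tuply monoidal structures directly.

Such a definition is now standard: a $k$-tuply monoidal $n$-category is an $n$-category with an action of the little cubes operad $E_k$. By the additivity theorem \cite{Dunn,HA} this amounts to $k$ interchanging monoidal structures. It also amounts to a pointed $k$-degenerate $(n+k)$-category \cite{GH}, and the columns stabilise as predicted \cite{Simpson,HA,GH,Batanin}. For recent work on the individual entries see \cite{CC,Stenzel}.

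In this paper we ask how far the extrapolation can go. Suppose that a row is known for every finite $n$. Is its entry at $n=\omega$ then determined? The answer depends on $k$ modulo $4$.

\subsection{Totalities of structures}

To make the question precise we compare totalities. Write $n\cat{Cat}$ for the $\infty$-category of weak $n$-categories, weak functors and invertible higher morphisms. An operad $P$ in spaces has an $\infty$-category $\Alg_P(n\cat{Cat})$ of algebras, with a forgetful functor to $n\cat{Cat}$. All our operads will have a unit and no non-trivial unary operations, that is, $P(0)=P(1)=*$.

\begin{Defi}
An operad $P$ \emph{fits row $k$} if for every finite $n$ there is an equivalence
\[\Alg_P(n\cat{Cat})\simeq \Alg_{E_k}(n\cat{Cat})\]
over $n\cat{Cat}$. It is \emph{exotic} if, in addition, it is not equivalent to $E_k$.
\end{Defi}

Such an operad gives the correct objects, functors and invertible higher morphisms in every finite column. The columns are compared one at a time. If the equivalences for different $n$ can be chosen compatibly then $P\simeq E_k$, so the question is whether such a choice is always possible.

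This is also a form of the recognition problem for $E_k$-operads discussed by Fiedorowicz \cite{Fied}. We will see that, for $k\geq3$, an operad fits row $k$ exactly when for every $r$ its part of arity at most $r$ is equivalent to that of $E_k$. So when exotic operads exist, $E_k$ cannot be characterised by any list of homotopical properties each of which involves finitely many arities.

\subsection{Results}

The closest earlier results are the following. We write $\Aut$ for the space of homotopy automorphisms.

\begin{itemize}
\item Inequivalent spaces may have the same $n$-type for all $n$ \cite{Adams,Gray}. Such spaces are classified by a $\limone$ set \cite{Wilk,MM}. A simply connected finite complex is determined by its $n$-types, so this phenomenon does not occur for the individual spaces of $E_k$.

\item There are simple homotopical recognition principles for $E_1$, $E_2$ and $E_\infty$. For other $k$ there are criteria using extra structure in all arities at once \cite{Berger,Fied}. Rationally, Fresse and Willwacher \cite{FW} characterise $E_k$ for $k\geq 3$ by its homology, together with an involution when $4$ divides $k$.

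\item Horel \cite{Horel} proved that $\Aut(E_2)\simeq O(2)$. Fresse, Turchin and Willwacher \cite{FTW,FW2} described the automorphisms of the \emph{rationalisation} of $E_k$ by graph homology.

\item Krannich and Kupers \cite{KK} compared $\Aut(E_k)$ with its rational counterpart through the tower of arity truncations. They obtained a dichotomy: either the rational homotopy groups agree or some homotopy group is uncountable. Their applications did not require deciding which alternative holds.
\end{itemize}

Our results are as follows.

\begin{mainthm}\label{A}
Let $k\geq1$.
\begin{enumerate}
\item If $k\not\equiv3\pmod4$, every operad that fits row $k$ is equivalent to $E_k$.
\item If $k\equiv3\pmod4$, uncountably many pairwise inequivalent operads fit row $k$. Each is equivalent to $E_k$ in every bounded range of arities. No two of them have $\infty$-categories of algebras in $\omega$-groupoids that are equivalent compatibly with the forgetful functors.
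\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{B}
The group $\pi_m\Aut(E_k)$ is uncountable whenever $0\leq m\leq k-4$ and $m+k\equiv2\pmod4$. Indeed it has uncountably many elements that act trivially on every Postnikov truncation of $E_k$, and hence on every finite entry of row $k$. There is such an $m$ for every $k\geq5$.
\end{mainthm}

\begin{mainthm}\label{C}
If $k\equiv3\pmod4$, there are uncountably many inequivalent operads $P$ with $P\otimes E_1\simeq E_{k+1}$, where $\otimes$ is the tensor product of $\infty$-operads.
\end{mainthm}

We know of no earlier example of an exotic operad. Theorem~\ref{B} shows that the uncountable alternative of Krannich and Kupers occurs for all $k\geq 5$, and Theorem~\ref{C} says that $E_1$ cannot be cancelled in the additivity theorem. Our exotic operads are obtained from a $\limone$ set, and we do not give a point-set model of any one of them.

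The paper is organised as follows. In Section~\ref{trunc} we reduce the problem to one about extending automorphisms of $E_k$ from bounded arity to higher arity. Section~\ref{neck} contains the main new construction, an integer invariant of such automorphisms. The further an automorphism extends, the more primes must divide its invariant. In Section~\ref{graphs} we show that the invariant detects the rational automorphisms associated with graphs having one loop. In Section~\ref{denom} we show that, in any bounded range of arities, the denominators of a rational automorphism can be cleared. Section~\ref{overall} combines these facts. The full calculation of \cite{FTW,FW2} is used only for part 1 of Theorem~\ref{A}, and through it for Theorem~\ref{C}.

\section{Truncated operads}\label{trunc}

An operad can be truncated by homotopical degree or by arity. The first truncation corresponds to the columns of the Periodic Table, and the second is better suited to calculation. In this section we relate the two.

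\subsection{Background}

An \emph{operad} is a one-sorted symmetric operad $P$ in spaces with $P(0)=P(1)=*$. We index it by finite sets. Composing with the point of $P(0)$ gives restriction maps $P(I)\to P(B)$ for $B\subseteq I$. An \emph{$r$-truncated operad} has the same structure for sets of size at most $r$, and $P^{\leq r}$ is the truncation of $P$. Inverting aritywise weak equivalences gives $\infty$-categories $\cat{Op}$ and $\cat{Op}_r$. Mapping spaces, limits and algebras are meant in the $\infty$-categorical sense. We use the following known facts.

\begin{description}
\item[(O1)] The $r$-truncated operads in sets are the models of a many-sorted algebraic theory $\cat T_r$, and $\cat{Op}_r$ is the $\infty$-category of product-preserving functors from $\cat T_r$ to spaces \cite[5.5.9.3]{HTT}. The same holds for $\cat{Op}$, whose theory is the colimit of the $\cat T_r$. Hence $\cat{Op}\simeq\lim_r\cat{Op}_r$.

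\item[(O2)] $\cat{Op}$ is equivalent to the $\infty$-category of $\infty$-operads with one colour and with contractible spaces of nullary and unary operations \cite{FTWsub,GW,ACP}.

\item[(O3)] Truncation has a right adjoint, given by $(\cosk_rY)(I)=\lim Y(B)$, where $B$ runs over the subsets of $I$ of size at most $r$ \cite{Fbook,DL}.
\end{description}

The Postnikov truncation $\tau_n$ preserves finite products, as does rationalisation of simply connected spaces. By (O1) both can be applied to operads arity by arity. We denote rationalisation by a subscript $\Q$.

We write $E=E_k$ and use the Fulton--MacPherson model \cite{Salv,LV}. Thus $E(I)$ is a compact manifold with corners, whose interior is the space of injections $I\to\R^k$ modulo translations and positive scalings. In particular $E(2)=S^{k-1}$. For $|I|\geq2$, each $x\in E(I)$ has a \emph{macroscopic location} $m(x)$. This is a non-constant map $I\to\R^k$ modulo translations and scalings, and it depends continuously on $x$. If a non-constant map $m$ has fibres $B_1,\dots,B_s$, it defines an interior point of $E(s)$. Composition with that point is a homeomorphism from $\prod_a E(B_a)$ onto the set of $x$ with $m(x)=m$.

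For $k\geq3$ we also need the following.

\begin{description}
\item[(E1)] The space $E(I)$ is simply connected. Its cohomology is generated by the classes $\omega_{ab}$ of degree $k-1$ pulled back from $E(\{a,b\})$, and the product of these classes along any closed walk is zero. Its rational homotopy Lie algebra is generated by $\pi_{k-1}$ \cite{FH}.

\item[(E2)] The map $E(I)\to\lim_{B\subsetneq I}E(B)$ is $((|I|-1)(k-2)+1)$-connected \cite{GW}.

\item[(E3)] For each $r$ there is a number $d$ with the following property. If $Y\to Y'$ is a map in $\cat{Op}_r$ that is $n$-connected in each arity, then $\Map(E^{\leq r},Y)\to\Map(E^{\leq r},Y')$ is $(n-d)$-connected.
\end{description}

Fact (E3) follows from the description of the arity tower in \cite{Fbook,GW}. Extending a map from arity $s-1$ to arity $s$ means finding a $\Sigma_s$-equivariant lift of $\partial E(s)\subseteq E(s)$ against $Y(s)\to\lim_{B\subsetneq s}Y(B)$, and $(E(s),\partial E(s))$ is a finite free $\Sigma_s$-complex.

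\subsection{Basic results}

In the first part of the next theorem we allow $n=\omega$. Then $\tau_\omega P=P$, and $\omega\cat{Cat}$ may be read as the $\infty$-category of $\omega$-groupoids, that is, of spaces. It may also be read as any $\infty$-category of higher categories containing these as a full subcategory closed under finite products.

\begin{thm}\label{reduce}\mbox{}
\begin{enumerate}
\item For $0\leq n\leq\omega$, operads $P$ and $P'$ have $\Alg_P(n\cat{Cat})\simeq\Alg_{P'}(n\cat{Cat})$ over $n\cat{Cat}$ if and only if $\tau_nP\simeq\tau_nP'$.
\item For $k\geq3$, an operad $P$ fits row $k$ if and only if $P^{\leq r}\simeq E^{\leq r}$ for all $r$.
\item For $k\geq3$, the equivalence classes of operads that fit row $k$ are in bijection with $\limone_r\pi_0\Aut(E^{\leq r})$.
\item For $k\geq3$ and $i\geq1$, the group $\limone_r\pi_i\Aut(E^{\leq r})$ embeds in $\pi_{i-1}\Aut(E)$. Its elements act trivially on every $\tau_nE$.
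\end{enumerate}
\end{thm}

\begin{proof}
(1) The mapping spaces of $n\cat{Cat}$ are $n$-truncated, so $P$ and $\tau_nP$ have the same algebras there \cite{SY}.

Conversely, an equivalence over $n\cat{Cat}$ restricts to the algebras in $n$-groupoids. Let $U$ be the forgetful functor on these. The action of $P$ gives a map from $\tau_nP$ to the endomorphism operad of $U$. By the Yoneda lemma, the space of transformations $U^I\to U$ is the free algebra on the set $I$, namely
\[\tau_n\coprod_s\,(P(s)\times I^s)_{h\Sigma_s}.\]
The map from $\tau_nP(I)$ is an equivalence onto the components in which each element of $I$ is used exactly once. These components are the generic elements of the analytic functor $I\mapsto\coprod_s\pi_0P(s)\times_{\Sigma_s}I^s$, and so are determined by that functor \cite{Joyal}. Thus $U$ determines $\tau_nP$ as a suboperad of its endomorphism operad.

(2) Suppose $P$ fits row $k$. By part 1, $\tau_nP\simeq\tau_nE$ for all finite $n$. So $P(s)$ is simply connected and has the same homology groups as $E(s)$. Fix $r$ and take $n$ large. By (E3) the map $E^{\leq r}\to\tau_nP^{\leq r}$ lifts to $P^{\leq r}$. The lift is an isomorphism on homology in degrees up to $n$, and neither side has homology above degree $n$. It is therefore an equivalence.

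Conversely, suppose $P^{\leq r}\simeq E^{\leq r}$ for all $r$. Then (E2) holds for $P$. The map $P(I)\to(\cosk_rP^{\leq r})(I)$ is a finite composite of base changes of the maps in (E2), for sets of size greater than $r$. So it is $(r(k-2)+1)$-connected. For $r>n$ we obtain
\[\tau_nP\simeq\tau_n\cosk_rP^{\leq r}\simeq\tau_n\cosk_rE^{\leq r}\simeq\tau_nE.\]

(3) and (4) By part 2 and (O1), the space of operads that fit row $k$ is $\lim_rB\Aut(E^{\leq r})$. Also $\Aut(E)=\lim_r\Aut(E^{\leq r})$. The bijection and the embedding are given by the Milnor sequences of these towers \cite[IX.3.1]{BK}. An element of the $\limone$ term acts trivially on every $E^{\leq r}$, and hence on $\tau_nE\simeq\tau_n\cosk_rE^{\leq r}$.
\end{proof}

Recall that a tower of groups is \emph{Mittag-Leffler} if, in each of its terms, the images of the later terms eventually stabilise. For a tower of countable groups, $\limone$ is a point if the tower is Mittag-Leffler and is uncountable otherwise \cite{Gray,MM}. So we must decide whether an automorphism that extends sufficiently far up the tower extends arbitrarily far.

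\section{Necklaces}\label{neck}

In this section we construct the obstruction to extending automorphisms. From here until Section~\ref{overall} we assume $k\geq3$.

\subsection{Overview}

The sides of a closed polygon in $\R^k$ sum to zero. Their directions therefore cannot all lie in an open hemisphere of $S^{k-1}$. The tuples of directions that are excluded in this way form a space equivalent to $S^{k-1}$, whatever the number of sides.

This observation can be expressed using only the operad. The direction of a side is a restriction to arity 2, and a polygon degenerates by operadic composition. Inserting sides of length zero relates polygons of different sizes. We obtain a diagram of spectra indexed by cyclically ordered sets, on which every automorphism of $E$ acts. The diagram turns out to be constant, with two cells, and its indexing category has classifying space $\CP^\infty$. An automorphism can mix the two cells, and the mixing is a stable map from $\CP^\infty$ to $S^{k-1}$.

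For $l\geq1$, a stable map $\CP^\infty\to S^{2l}$ has degree zero. On a finite skeleton the degree may be non-zero, but Steenrod operations make it divisible by more and more primes as the skeleton grows. This is the mechanism behind Gray's phantom maps out of $\CP^\infty$ \cite{Gray}, and our construction transfers it to $E_k$. Rationally, the construction is modelled on Kontsevich's configuration space integral for a graph with one loop \cite{Kont1}.

\subsection{Basic results}

A \emph{necklace} is a non-empty finite cyclically ordered set $C$. We regard it as the set of edges of an oriented cycle, and write $I_C$ for the set of vertices. Let $\Lambda$ be the category of necklaces and injections preserving the cyclic order. A morphism $C\to C'$ induces a surjection $I_{C'}\to I_C$, by contracting the edges outside $C$. Let $\Lambda_r$ be the full subcategory of necklaces of size at most $r$.

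The classifying space $|\Lambda|$ is equivalent to $\CP^\infty$ (see \cite{Igusa}), and we write $u$ for a generator of its second cohomology group. The proper non-empty subsets of a necklace of size $s$ form the boundary of an $(s-1)$-simplex. So $|\Lambda_s|/|\Lambda_{s-1}|$ is a pointed homotopy orbit space of $S^{s-1}$ by $\Z/s$. It follows that, with any coefficients,
\begin{equation}\label{range}
H^m(|\Lambda|)\to H^m(|\Lambda_r|)\ \mbox{ is bijective for $m<r-1$ and injective for $m=r-1$.}
\end{equation}

Let $R$ be the sphere spectrum $\Sph$ or the field $\Q$. We consider truncated operads $P$ for which $P(2)$ has the $R$-homology of $S^{k-1}$; for $R=\Sph$ this means that it is stably equivalent to $S^{k-1}$.

\begin{thm}\label{N}
To each such $r$-truncated operad $P$ we can assign a functor $N_R(P)$ from $\Lambda_r$ to $R$-modules, with the following properties.
\begin{enumerate}
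\item The construction is functorial for aritywise $R$-homology equivalences, and sends them to equivalences. It is compatible with lowering $r$. Moreover $N_\Q(P)\simeq\Q\otimes N_\Sph(P)$ naturally, whenever $N_\Sph(P)$ is defined.
\item The functor $N_\Sph(E)$ on $\Lambda$ is equivalent to the constant functor with value $\Sph\oplus\Sph^{1-k}$.
\end{enumerate}
\end{thm}

We prove the two parts in the next two subsections, and then extract the invariant.

\subsection{The construction}\label{construction}

Fix a necklace $C$. For a partition $\pi$ of $I_C$, let $C_\pi$ be the set of edges whose two ends lie in the same block. We write $P(\pi)$ for the value of $P$ on the set of blocks. If $\pi'$ refines $\pi$, put
\[P(\pi'/\pi)=\prod_{B\in\pi}P(\{\mbox{blocks of $\pi'$ contained in $B$}\}).\]
An edge in $C_\pi\setminus C_{\pi'}$ determines an ordered pair of distinct blocks of $\pi'$ inside one block of $\pi$. Restricting to these pairs gives a map
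\[\dir\colon P(\pi'/\pi)\lra P(2)^{C_\pi\setminus C_{\pi'}}.\]

Define a category $\cW(C)$ internal to spaces as follows.
\begin{itemize}
\item An object is a triple $(\pi,x,w)$ with $x\in P(\pi)$ and $w\in P(2)^{C_\pi}$.
\item A morphism $(\pi',x',w')\to(\pi,x,w)$, where $\pi'$ refines $\pi$, is an element $y\in P(\pi'/\pi)$ such that $x'=x\circ y$ and $w=(\dir y,w')$.
\end{itemize}
The space of $n$-simplices in its nerve is
\begin{equation}\label{nerve}
\coprod P(\pi_0)\times P(\pi_1/\pi_0)\times\dots\times P(\pi_n/\pi_{n-1})\times P(2)^{C_{\pi_n}},
\end{equation}
where the union is over chains of successively finer partitions. Degeneracies are inclusions of summands, since $P(1)=*$. Let $\cW^\circ(C)$ be the full subcategory on the objects whose partition has at least two blocks, and put
\[M_P(C)=|\cW(C)|/|\cW^\circ(C)|.\]
This is a bar construction. By \eqref{nerve} it uses only arities up to $|C|$, and it preserves homology equivalences.

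For a morphism $C\to C'$, a partition $\pi$ of $I_C$ pulls back to a partition of $I_{C'}$ with the same set of blocks. The edges of $C'$ lying within blocks are those of $C_\pi\sqcup(C'\setminus C)$. We therefore have maps
\[M_P(C)\wedge\bigl(P(2)^{C'\setminus C}\bigr)_+\lra M_P(C'),\]
strictly compatible with composition in $\Lambda_r$.

\begin{Defi}
A \emph{necklace module} $(A,M)$ in a symmetric monoidal $\infty$-category consists of objects $A$ and $M(C)$, together with maps $M(C)\otimes A^{\otimes(C'\setminus C)}\to M(C')$ compatible with identities and composition. More precisely, it is an algebra for the coloured operad in sets that describes this structure.
\end{Defi}

Necklace modules can be tensored termwise, and restricted along any map $A'\to A$. Those for which $A$ is the unit object are just functors on the category of necklaces. Every object $J$ has a \emph{tautological} module, $C\mapsto J^{\otimes C}$.

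Now apply $R\otimes\Sigma^\infty$ to $(P(2)_+,M_P)$. Let $J$ be the fibre of the augmentation $R\otimes\Sigma^\infty P(2)_+\to R$. It is invertible, by our assumption on $P(2)$. Restrict the module to $J$ and tensor it with the tautological module of $J^{-1}$. The result is a functor on $\Lambda_r$, with values
\[N_R(P)(C)=\bigl(R\otimes\Sigma^\infty M_P(C)\bigr)\otimes_R(J^{-1})^{\otimes C}.\]
Each step is natural in $P$ and commutes with rationalisation. This proves part 1 of Theorem~\ref{N}.

\subsection{Polygons}

We now take $P=E$ and write $S=S^{k-1}=E(2)$. Let $Z_C\subseteq S^C$ be the closed set of tuples whose convex hull contains the origin. Its complement $U_C$ consists of the tuples lying in some open hemisphere. The one-point compactifications $U_C^+=S^C/Z_C$ form a necklace module over $S_+$, since $Z_C\times S^{C'\setminus C}\subseteq Z_{C'}$.

\begin{lem}\label{polygon}
There is a map of necklace modules $M_E(C)\to U_C^+$ that is a stable equivalence for every $C$.
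\end{lem}

\begin{proof}
The objects of $\cW(C)$ with one block form the space $S^C$. Every object $(\pi,x,w)$ has a unique morphism to such an object, namely to $(\dir x,w)$. This gives an equivalence $|\cW(C)|\to S^C$, compatible with the module structures. It suffices to show that it restricts to a homology equivalence $|\cW^\circ(C)|\to Z_C$.

Let $W$ be the compact space of pairs $(m,v)$ of the following kind. Here $m\colon I_C\to\R^k$ is a non-constant map modulo translations and scalings, and $v\in S^C$. For each edge $e$ from $a$ to $b$ we require $m(b)-m(a)$ to be a non-negative multiple of $v_e$. These differences sum to zero and do not all vanish, so $v\in Z_C$. Sending $(\pi,x,w)$ to the macroscopic location of $x$, together with $(\dir x,w)$, factors our map as
\[|\cW^\circ(C)|\lra W\lra Z_C.\]

The fibre of the second map over $v$ is the set of $(t_e)_{e\in C}$ with $t_e\geq0$, $\sum t_e=1$ and $\sum t_ev_e=0$. It is non-empty and convex.

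The fibre of the first map over $(m,v)$ is the classifying space of the full subcategory of objects lying over $(m,v)$. Let $\pi_m$ be the partition into fibres of $m$, and regard $m$ as an interior point of $E(\pi_m)$. If $(\pi,x,w)$ lies over $(m,v)$, then $x=m\circ y$ for a unique $y\in E(\pi/\pi_m)$, which depends continuously on $x$. So $(\pi_m,m,v|_{C_{\pi_m}})$ is a terminal object, and this fibre is contractible too.

All three spaces are compact Hausdorff. By the Vietoris--Begle theorem both maps are isomorphisms on \v Cech cohomology. The space $Z_C$ is semi-algebraic, and $|\cW^\circ(C)|$ is built by finitely many attachments of products of simplices with compact manifolds with corners. Both are therefore compact absolute neighbourhood retracts, for which \v Cech and singular cohomology agree. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{N}, part 2]
By Lemma~\ref{polygon} we may compute $N=N_\Sph(E)$ from the module $U_C^+$. For $v\in S$, let $H_v$ be the open hemisphere centred at $v$. The open inclusions $H_v\subseteq S$ and $H_v^C\subseteq U_C$ give collapse maps
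\[S_+\lra H_v^+,\qquad U_C^+\lra(H_v^+)^{\wedge C}.\]
These form a map to the tautological module of $H_v^+$, depending continuously on $v$. The composite $J\to\Sigma^\infty S_+\to\Sigma^\infty H_v^+$ is an equivalence, so it identifies the target with the tautological module of $J$. We obtain a family of natural transformations from $N$ to the constant functor $\Sph$, parametrised by $S$. Equivalently, we have one natural transformation
\[N\lra\Hom(\Sigma^\infty S_+,\Sph)\simeq\Sph\oplus\Sph^{1-k}\]
to a constant functor.

If $C$ has one element then $U_C=S$. The map is then given on homology by the Thom class of the diagonal in $S\times S$, so it is an equivalence by Poincar\'e duality. It remains to show that $N(\{e\})\to N(C)$ is an equivalence for $e\in C$. That is, we must show that
\[\Sigma^\infty S_+\otimes J^{\otimes(C\setminus\{e\})}\lra\Sigma^\infty U_C^+\]
is an isomorphism on homology.

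The projection $U_C\to S$ to the coordinate $e$ is a homotopy equivalence. Indeed, moving every coordinate towards $v_e$ along the shorter great circle stays in $U_C$, and retracts it onto the diagonal. The reduced homology of $U_C^+$ is Poincar\'e dual to the cohomology of the oriented manifold $U_C$. It therefore has a basis given by the images of $[\mathrm{pt}]\times[S^{C\setminus\{e\}}]$ and $[S]\times[S^{C\setminus\{e\}}]$, as required.
\end{proof}

\subsection{The invariant}\label{invariant}

Fix an odd number $j=2l+1$ with $3\leq j\leq k$, and put $i=k-j$. Fix also an equivalence as in part 2 of Theorem~\ref{N}. The space $\Aut(E^{\leq r})$ acts on the constant functor $\Sph\oplus\Sph^{1-k}$ on $\Lambda_r$. Taking the matrix entry from $\Sph^{1-k}$ to $\Sph$, an element $\varphi\in\pi_i\Aut(E^{\leq r})$ gives a stable map
\[\Sigma^\infty|\Lambda_r|_+\lra\Sph^{k-1-i}=\Sph^{2l}.\]
Suppose $r>j$. By \eqref{range} this map pulls back the generator of $H^{2l}(\Sph^{2l};\Z)$ to $c(\varphi)u^l$, for a unique integer $c(\varphi)$. This integer depends only on the restriction of $\varphi$ to arities at most $j+1$.

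\begin{cor}\label{divisible}
Let $p$ be an odd prime and let $r\geq j+2(p-1)$. Then $p$ divides $l\cdot c(\varphi)$ for every $\varphi\in\pi_i\Aut(E^{\leq r})$.
\end{cor}

\begin{proof}
The class $c(\varphi)u^l$ is pulled back from a sphere, so the Steenrod power $\mathcal P^1$ vanishes on its reduction modulo $p$. But
\[\mathcal P^1\bigl(c(\varphi)u^l\bigr)=l\,c(\varphi)\,u^{l+p-1},\]
and $u^{l+p-1}$ is non-zero in $H^*(|\Lambda_r|;\Z/p)$ by \eqref{range}.
\end{proof}

\begin{cor}\label{detect}
Let $r>j$ and $\varphi\in\pi_i\Aut(E^{\leq r})$. Suppose that the image of $\varphi$ in $\pi_i\Aut(N_\Q(E^{\leq r}))$ is non-trivial. If $i=0$, suppose also that it acts trivially on the homology of each $N_\Q(E)(C)$. Then $c(\varphi)\neq0$.
\end{cor}

\begin{proof}
The image of $\varphi$ is a matrix of rational cohomology classes of $|\Lambda_r|$. The diagonal entries have degree $-i$. They vanish if $i>0$, and they equal $1$ by hypothesis if $i=0$. One off-diagonal entry has degree $1-k-i<0$ and so vanishes. The other is $c(\varphi)u^l$, which must therefore be non-zero.
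\end{proof}

\section{Graphs}\label{graphs}

We now find rational automorphisms that act non-trivially on $N_\Q$. The graph operad used here is due to Kontsevich \cite{Kont2}, and the action of the graph complex on it is due to Willwacher \cite{Will}. The automorphisms are among those studied in \cite{FTW}. What is new is the calculation of their action on necklaces.

\subsection{Basic results}

\begin{thm}\label{rational}
Let $3\leq j\leq k$ with $j\equiv2k+1\pmod4$, and put $i=k-j$. There is an element $\psi\in\pi_i\Aut(E_\Q)$ such that, for every $r\geq j$, every positive power of $\psi$ has non-trivial image in $\pi_i\Aut(N_\Q(E_\Q^{\leq r}))$. If $i=0$, then $\psi$ acts trivially on the homology of $E_\Q$ and of each $N_\Q(E_\Q)(C)$.
\end{thm}

The proof occupies the rest of this section. All vector spaces are over $\Q$, and $\Q[m]$ is a line in homological degree $m$. We write $\pm$ for signs whose values will not matter.

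\subsection{The graph operad}

Let $\Gra(I)$ be spanned by the graphs with vertex set $I$ in which no edge joins a vertex to itself. Edges have degree $k-1$, and reversing an edge multiplies a graph by $(-1)^k$. These spaces form a graded operad: one inserts a graph at a vertex and reconnects the loose edges in all possible ways.

Let $\fc$ be the cooperad Koszul dual to the operad of Lie brackets of degree $k-1$. Thus $\fc(I)=\Q[k]^{\otimes I}\otimes\Q[-k]$ for non-empty $I$. For a differential graded operad $\mathfrak p$ we have the convolution Lie algebra
\[\Conv(\mathfrak p)=\prod_{s\geq2}\Hom_{\Sigma_s}(\fc(s),\mathfrak p(s)).\]
Its Maurer--Cartan elements are the twisting morphisms from $\fc$ to $\mathfrak p$ \cite{LoV}.

An element of $\Conv(\Gra)$ is a series of unlabelled graphs. A graph with $v$ vertices and $e$ edges has degree $(k-1)e-k(v-1)$. Let $\mu$ be the graph with two vertices and one edge, of degree $-1$. Let $L$ be the cycle of length $j$, of degree $i$. We have
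\[[\mu,\mu]=0,\qquad[\mu,L]=0,\qquad L\neq0.\]
The last statement is where the congruence on $j$ is used: it says that all symmetries of the cycle act with sign $+1$. See \cite[Section 3]{Will}.

Let $\Tw(I)$ consist of series of graphs with \emph{external} vertices $I$ and any number of unlabelled \emph{internal} vertices, each of degree $-k$. This is again an operad, and the Lie algebra $\Conv(\Gra)$ acts on it by derivations $\cL_\gamma$ \cite[Appendix I]{Will}.

We recall the meaning of this action. On a suitably shifted $\Gra$-algebra, an element $\gamma\in\Conv(\Gra)$ defines a formal vector field, whose value at $z$ is found by putting $z$ at every vertex. The convolution bracket is the bracket of vector fields. An element of $\Tw(I)$ defines a tensor field with inputs $I$ and one output, by putting $z$ at the internal vertices. Then $\cL_\gamma$ is the Lie derivative. Identities between graphs may be checked in this language, since free algebras detect them.

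For $\gamma\in\Conv(\Gra)$, let $\tilde\gamma\in\Conv(\Tw)$ be the sum over all ways of declaring at least two vertices of $\gamma$ to be external and the others internal.

\begin{lem}\label{homotopy}
In $\Conv(\Tw)$ we have $\cL_L\mu=\pm\bigl(\cL_\mu\tilde L+[\mu,\tilde L]\bigr)$.
\end{lem}

\begin{proof}
A vector field $\gamma$ acts diagonally on pairs of points $(z,z+x)$. In the coordinates $(z,x)$ this action is
\[\gamma(z)\,\partial_z+\bigl(\gamma(z+x)-\gamma(z)\bigr)\,\partial_x.\]
Its part of order at most one in $x$ is the tangent lift of $\gamma$, and bracketing with the tangent lift is the Lie derivative. The remaining part is $\tilde\gamma$. Both the diagonal action and the tangent lift preserve brackets. Subtracting gives
\[\widetilde{[\gamma,\nu]}=\cL_\gamma\tilde\nu-(-1)^{|\gamma||\nu|}\cL_\nu\tilde\gamma+[\tilde\gamma,\tilde\nu].\]
Now take $\gamma=\mu$ and $\nu=L$, and note that $\tilde\mu=\mu$.
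\end{proof}

\subsection{The automorphism}

The graphs in which every connected component has an external vertex form a suboperad of $\Tw$, stable under $\cL_\mu$ and $\cL_L$. Let $\cG'$ be its predual, consisting of finite sums of such graphs. Gluing along external vertices makes $\cG'(I)$ a free graded commutative algebra. Its generators are the \emph{internally connected} graphs. These are the single edges between external vertices, and the graphs whose internal vertices span a connected subgraph and meet every edge.

The transpose of $\cL_\gamma$ is a signed sum of terms of two kinds. The first kind contracts a full subgraph isomorphic to $\gamma$ that has at most one external vertex. The second deletes a set of internal vertices such that collapsing all the other vertices to a point would leave $\gamma$. The graphs $\mu$ and $L$ stay connected when a vertex is removed. So for these graphs the internal vertices involved in any one term lie in a single internally connected factor. Hence
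\[d=\cL_\mu\qquad\mbox{and}\qquad D=\cL_L\]
act on $\cG'(I)$ as derivations of the product. They lower the number of internal vertices by $1$ and by $j-1$ respectively. They satisfy $d^2=0$ and $[d,D]=0$.

We use two theorems.
\begin{description}
\item[(G1)] The map $\cG'\to H^*(E;\Q)$ sending an edge $ab$ to $\omega_{ab}$, and graphs with internal vertices to zero, is a quasi-isomorphism of cooperads in commutative differential graded algebras \cite{Kont2,LV}, \cite[Section 3]{Will}.
\item[(G2)] The derived Sullivan realisation of the cooperad $H^*(E;\Q)$, including its arity zero term, is equivalent to $E_\Q$ \cite{FW}.
\end{description}

To remove the unary operations, let $\cG(I)$ be the quotient of $\cG'(I)$ by the generators that meet only one external vertex. This corresponds to passing to the suboperad of operations whose unary restrictions are identities. So $\cG$ is again a cooperad, and it inherits $d$ and $D$. The algebra $\cG'(I)$ is obtained from $\bigotimes_{a\in I}\cG'(\{a\})$ by attaching free generators in order of their number of edges, and $\cG'(\{a\})\simeq\Q$ by (G1). Hence $\cG'\to\cG$ is a quasi-isomorphism. The same ordering shows that each $\cG(I)$ is cofibrant as a $\Z$-graded commutative differential algebra.

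Let $\Omega(\Delta^n)$ be the algebra of polynomial forms on the $n$-simplex, and put
\[G(I)=\Hom(\cG(I),\Omega(\Delta^\bullet)).\]
This is a simplicial operad, and it computes the derived realisation in each arity. By (O1), (G1) and (G2) we have $G\simeq E_\Q$. Since $\cG(I)$ is homotopy equivalent to the minimal model of $E(I)$, the evaluation map from $\cG(I)$ to the forms on $G(I)$ is a quasi-isomorphism.

Choose a form $\alpha$ of top degree on $\Delta^i$ with integral $1$; for $i=0$ this means $\alpha=1$. Since $D$ is locally nilpotent, $\exp(\alpha D)$ is an automorphism of $\Omega(\Delta^i)\otimes\cG$. It preserves the differential, the product and the cooperad structure, and it restricts to the identity over $\partial\Delta^i$. It therefore defines a family of operad maps $\Delta^i\times G\to G$ that is the identity over the boundary. We take $\psi\in\pi_i\Aut(G)$ to be its class. If $i=0$ then $\psi$ fixes every edge $\omega_{ab}$, so it acts trivially on homology.

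\subsection{The action on necklaces}

We first write down a chain model for $N_\Q(G)$. Let $\fg$ be the operad dual to $\cG$, and let $\fe=H_*(E;\Q)$. By (G1) the map $\fe\to\fg$ is a quasi-isomorphism. The element $\mu$ is a twisting morphism from $\fc$ to $\fe$. The element $\tilde L$ lies in $\Conv(\fg)$, since each arc of internal vertices on the cycle ends at two distinct external vertices. Tensor products of duals are always completed, so that they are the duals of the corresponding tensor products.

Let $\cA$ be the minimal model of $S^{k-1}$. It has a generator $\omega$ of degree $k-1$ and, when $k$ is odd, a second generator $\eta$ with $d\eta=\omega^2$. Map $\cA$ to $\cG(2)$ by sending $\omega$ to the edge and $\eta$ to a primitive of its square. As $d$ removes exactly one internal vertex, we may choose this primitive to consist of graphs with one internal vertex. The resulting map is a quasi-isomorphism. Its image is killed by $D$, because $j-1\geq2$. Let $A$ be the dual of $\cA$, and let $1^*,\omega^*\in A$ be the cycles dual to $1$ and $\omega$ in the monomial basis.

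Multiplication in $\cG$ gives, by duality, maps $\dir\colon\fg(\pi'/\pi)\to A^{\otimes(C_\pi\setminus C_{\pi'})}$. Replace each factor in \eqref{nerve} by its model, using $\cG$ for the operad and $\cA$ for the edge labels. The evaluation maps to forms are quasi-isomorphisms, and they commute with the simplicial and necklace structure maps. So the chains on $M_G(C)$ are modelled by the simplicial bar construction of $\fg$ with coefficients in these tensor powers of $A$. By the levelisation theorem \cite[Section 4]{Fpart}, this is naturally quasi-isomorphic to the operadic bar construction
\[M_\fg(C)=\bigoplus_\pi\mathrm{Bar}(\fg)(\pi)\otimes A^{\otimes C_\pi}.\]
Here $\mathrm{Bar}(\fg)$ is the usual cooperad of trees labelled by $\fg$, equal to $\Q$ in arity one. The differential is that of the factors, plus a term that removes a top vertex of a tree, merges the corresponding blocks, and applies $\dir$ to the label. Thus $N_\Q(G)$ is modelled by the functor
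\[N_\fg(C)=M_\fg(C)\otimes\Q[1-k]^{\otimes C},\]
in which a morphism of necklaces labels the new edges by $\omega^*$. We define $N_\fe$ in the same way. The map $N_\fe\to N_\fg$ is a quasi-isomorphism.

Since $D$ kills the image of $\cA$, we have $\dir\circ D=0$. So $D$ induces a natural chain map $D_N$ of degree $i$ on $N_\fg$, acting as a derivation on the labels of trees and by zero on $A$. By the definition of $\psi$, pulling back forms along $\Delta^i\times G\to G$ is modelled by $\exp(\alpha D)$. Hence the action of $\psi$ on $N_\Q(G)$ is represented by $D_N$ if $i>0$, and by $\exp(D_N)$ if $i=0$.

\begin{lem}\label{nonzero}
For $r\geq j$, the map $D_N$ is non-zero in the derived category of functors from $\Lambda_r$ to rational vector spaces.
\end{lem}

\begin{proof}
We will find maps into and out of $N_\fg$ whose composite with $D_N$ is non-zero.

\emph{Step 1: a homotopy.}
For $\beta\in\Conv(\fg)$, let $\hat\beta$ be the operator on
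\[\bigoplus_\pi\fc(\pi)\otimes A^{\otimes C_\pi}\otimes\Q[1-k]^{\otimes C}\]
that merges a set of at least two blocks, in all possible ways, and applies $\dir\circ\beta$. If $\beta$ is a twisting morphism, adding $\hat\beta$ to the differential of $A$ gives a complex $N_\beta(C)$. The cooperad map $\fc\to\mathrm{Bar}(\fg)$ determined by $\beta$ then gives a natural chain map $f_\beta\colon N_\beta\to N_\fg$. In particular we have $f=f_\mu$, which factors through $N_\fe$.

Extend scalars to the square-zero differential algebra with basis $1,\varepsilon,d\varepsilon$, where $\varepsilon$ has degree $-i$. By Lemma~\ref{homotopy}, for a suitable choice of sign the element
\[\beta=\mu+\varepsilon\,D\mu\pm d\varepsilon\,\tilde L\]
is a twisting morphism. Write $\Theta$ for the operator associated with $\tilde L$. Since $\dir\circ D=0$, the differential of $N_\beta$ is that of $N_\mu$ plus $\pm d\varepsilon\,\Theta$. So $\Theta$ is a chain map of degree $i$ on $N_\mu$. Moreover
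\[f_\beta=f+\varepsilon\,D_Nf+d\varepsilon\,h\]
for some natural map $h$. Take the coefficient of $d\varepsilon$ in the equation saying that $f_\beta$ is a chain map. It states that $h$ is a natural chain homotopy
\begin{equation}\label{Df}
D_Nf\simeq\pm f\Theta.
\end{equation}

\emph{Step 2: a map out.}
Define $\theta\colon N_\fe(C)\to\Q$ to be evaluation at $\omega^{\otimes C}$ on the summand with one block, and zero on the other summands. This is natural in $C$. To see that it is a chain map, note first that $\omega^{\otimes C}$ is a cocycle. Next, if $\pi$ has at least two blocks, the edges outside $C_\pi$ form a closed walk on the set of blocks. The product of their classes vanishes in $H^*(E(\pi))$ by (E1). So $\theta$ kills all boundaries coming from the other summands.

\emph{Step 3: a map in.}
For a non-empty subset $F\subseteq C$, let $\pi_F$ be the partition into fibres of $I_C\to I_F$. Let $x_F\in N_\mu(C)$ be a generator of $\fc(\pi_F)$ with all edges of $C\setminus F$ labelled by $\omega^*$. If $F$ is a single edge, that edge also lies in $C_{\pi_F}$, and we label it by $1^*$.

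The element $x_F$ has degree $|F|-k$. Merging two blocks with $\mu$ gives zero unless an edge joins them. Otherwise it labels one joining edge by $\omega^*$ and the other, if there is one, by $1^*$. Hence $dx_F=\sum_{e\in F}\pm x_{F\setminus\{e\}}$ for $|F|\geq2$, and $dx_F=0$ for $|F|=1$. So the $x_F$ span a subcomplex $K\subseteq N_\mu$, natural in $C$.

The element $x_F\in K(C)$ is the image of $x_F\in K(F)$. Thus the part $K_s$ spanned by the $x_F$ with $|F|=s$ is the functor freely generated by a one-dimensional representation of the automorphism group $\Z/s$ of a necklace of size $s$. That representation is
\[\Q[k]^{\otimes s}\otimes\Q[-k]\otimes\Q[1-k]^{\otimes s},\]
on which a rotation acts by its sign as a permutation. In particular $K$ is a bounded complex of projective functors on $\Lambda_r$. Also, when $s$ is even there are no non-zero natural maps from $K_s$ to the constant functor $\Q$.

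\emph{Step 4: the composite.}
Regard $f$ as a map to $N_\fe$, and consider the chain map $\theta f\Theta\colon K\to\Q$. It has degree $i=k-j$, so it is supported on $K_j$. Take $F=C$ of size $j$. The only term of $\Theta x_C$ that $\theta f$ sees is the one merging all $j$ blocks. So, up to sign, $\theta f\Theta(x_C)$ is the coefficient in $L$ of the labelled cycle $\prod_{e\in C}\omega_e$. This is non-zero because $L\neq0$.

A null-homotopy of this chain map would be a natural map $K_{j-1}\to\Q$. All such maps vanish, as $j-1$ is even. Since $K$ is a bounded complex of projectives, $\theta f\Theta$ is non-zero in the derived category. By \eqref{Df} and the quasi-isomorphism $N_\fe\to N_\fg$, the map $D_N$ is non-zero as well.
\end{proof}

The natural maps from $K$ to $\Q$ form Connes' complex for the cyclic cohomology of $\Q$. Up to a scalar, the cocycle in Step 4 is the familiar combinatorial representative of a power of the Euler class of a circle bundle; see \cite{Igusa}.

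\begin{proof}[Proof of Theorem~\ref{rational}]
If $i>0$, the $m$th power of $\psi$ acts by $mD_N$, which is non-zero by Lemma~\ref{nonzero}. If $i=0$ it acts by $\exp(mD_N)$. We have
\[\exp(mD_N)-1=mD_N\bigl(1+\tfrac12mD_N+\cdots\bigr),\]
and the last factor is a natural isomorphism, since $D_N$ is dual to a locally nilpotent map. So $\exp(mD_N)$ is not the identity in the derived category. Finally, the homology of $N_\fg(C)$ has dimension at most one in each degree, by Theorem~\ref{N}. The action on it is unipotent, and hence trivial.
\end{proof}

\section{Denominators}\label{denom}

We now compare rational and integral automorphisms in a fixed range of arities. The arguments adapt those used for spaces by Sullivan \cite{Sull} and Wilkerson \cite{Wilk2}. For the higher homotopy groups of spaces of truncated operad maps, compare \cite{KK}.

\subsection{Basic results}

Fix $r\geq2$ and put $X=E^{\leq r}$. Let $V_r\subseteq\pi_0\Aut(X_\Q)$ be the subgroup acting trivially on $H_{k-1}(X_\Q(2))$. We call a group \emph{divisible} if every element has roots of all orders, and \emph{uniquely divisible} if these roots are unique.

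\begin{thm}\label{clear}\mbox{}
\begin{enumerate}
\item The groups $\pi_i\Aut(X)$ are countable.
\item Every element of $V_r$, and every element of $\pi_i\Aut(X_\Q)$ for $i\geq1$, has a positive power that comes from $\Aut(X)$.
\item The kernel of $\pi_0\Aut(X)\to\pi_0\Aut(X_\Q)$ is finite.
\item The group $V_r$ is uniquely divisible, and every descending chain of divisible subgroups of $V_r$ stabilises.
\end{enumerate}
\end{thm}

\subsection{Postnikov stages}

By (O1), $X$ is a diagram of simply connected spaces on $\cat T_r$. Its homotopy groups are product-preserving diagrams $\Pi_n$ of abelian groups. Put $X_n=\tau_nX$. The map $X_n\to X_{n-1}$ is classified by a map
\[\kappa\colon X_{n-1}\lra K(\Pi_n,n+1),\]
as in any $\infty$-category of diagrams of spaces \cite[Section 7.2.2]{HTT}. With $n$ understood, write $H^m=\pi_0\Map(X_{n-1},K(\Pi_n,m))$, and $H^m=0$ for $m<0$.

Let $\Gamma_n$ be the space of automorphisms of $X_n$ that act trivially on homotopy groups. Then $\Gamma_1$ is contractible, and $\Gamma_n$ is the homotopy stabiliser of $\kappa$ in $\Gamma_{n-1}$. So we have exact sequences
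\begin{equation}\label{les}
\pi_{i+1}\Gamma_{n-1}\lra H^{n-i}\lra\pi_i\Gamma_n\lra\pi_i\Gamma_{n-1}\lra H^{n+1-i}.
\end{equation}
For $i\geq1$ these are sequences of abelian groups. For $i=0$ the last map is $g\mapsto g^*\kappa-\kappa$, and conjugation on the image of $H^n$ is induced by the action of $\pi_0\Gamma_{n-1}$ on $H^n$. The same constructions for $X_\Q$ give groups $\Gamma_n^\Q$, and rationalisation maps \eqref{les} to its rational analogue.

\begin{lem}\label{finite}
The groups $H^m$ are finitely generated. Their analogues for $X_\Q$ are the groups $H^m\otimes\Q$, on which each element of $\pi_0\Gamma_{n-1}^\Q$ acts unipotently.
\end{lem}

\begin{proof}
Let $\Phi$ be the free $r$-truncated operad monad on sequences of spaces $Y(2),\dots,Y(r)$. A point of $\Phi Y(s)$ is a tree with $s$ labelled leaves and at least two inputs at each vertex, each vertex being labelled by a restriction of a generator. So $\Phi Y(s)$ is a finite disjoint union of finite products of the spaces $Y(t)$. The monadic resolution of $X_{n-1}$ gives a first quadrant spectral sequence
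\[\bigoplus_{s=2}^rH^b\bigl((\Phi^aX_{n-1})(s);\Pi_n(s)\bigr)\Longrightarrow H^{a+b}.\]
All the spaces here have finite type. So the terms are finitely generated, and the spectral sequence for $X_\Q$ is obtained by tensoring with $\Q$. Finally, an automorphism of a simply connected rational space of finite type that is trivial on homotopy groups is unipotent on its minimal model, and hence on its cohomology. So $\pi_0\Gamma_{n-1}^\Q$ acts unipotently on every term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{clear}]
Apply (E3) to $X\to X_n$ and to $X_\Q\to\tau_nX_\Q$. It shows that, for given $i$ and large $n$, the endomorphism spaces of $X$ and $X_\Q$ have the same homotopy in degrees up to $i$ as those of their $n$th stages. A self-map that is invertible on the $n$th stage is invertible, since $X$ has no homology above degree $n$. So we may work with $X_n$ for large $n$.

By (E1), an element of $V_r$ acts trivially on $\pi_{k-1}$ in every arity, and hence on all rational homotopy groups. Therefore $V_r=\pi_0\Gamma_n^\Q$.

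(1) By \eqref{les} and Lemma~\ref{finite}, the groups $\pi_i\Gamma_n$ are polycyclic. The quotient of $\pi_0\Aut(X_n)$ by $\pi_0\Gamma_n$ acts faithfully on a finitely generated abelian group, so it is countable.

(2) We show by induction on $n$ that each $\psi\in\pi_i\Gamma_n^\Q$ has a positive power coming from $\pi_i\Gamma_n$. After passing to a power, we may assume that the image of $\psi$ at stage $n-1$ comes from some $g\in\pi_i\Gamma_{n-1}$. The image of $g$ in $H^{n+1-i}$ is then torsion. If $i\geq1$, it follows that a power of $g$ lifts to $\pi_i\Gamma_n$. If $i=0$, then $g$ permutes the finitely many classes that differ from $\kappa$ by torsion. So a power of $g$ fixes $\kappa$, and again lifts.

After passing to a further power we can thus write $\psi=x\varphi_\Q$, with $\varphi\in\pi_i\Gamma_n$ and $x\in H^{n-i}\otimes\Q$. Let $t$ be the automorphism of $H^{n-i}$ that describes conjugation by $\varphi$; it is the identity if $i\geq1$. Then
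\begin{equation}\label{power}
\psi^m=(x+tx+\dots+t^{m-1}x)\,\varphi_\Q^m.
\end{equation}
Let $H$ be the image of $H^{n-i}$ in $H^{n-i}\otimes\Q$, and choose $q$ with $x\in\frac1qH$. The map $y\mapsto x+ty$ permutes the finite set $\frac1qH/H$. If $m$ is its order, the sum in \eqref{power} lies in $H$. So $\psi^m$ comes from $\pi_i\Gamma_n$.

(3) We first show by induction that the kernel of $\pi_0\Gamma_n\to\pi_0\Gamma_n^\Q$ is a torsion group. An element of this kernel has a power that is trivial at stage $n-1$, and so is the image of some $x\in H^n$. Rationally, $x$ comes from $\pi_1\Gamma_{n-1}^\Q$. By the proof of (2), a multiple of $x$ agrees modulo torsion with an element coming from $\pi_1\Gamma_{n-1}$. So a further multiple of $x$ dies in $\pi_0\Gamma_n$, as required.

A polycyclic torsion group is finite. Any element of the kernel in (3) acts on the groups $\Pi_m(s)$, for $m\leq n$ and $s\leq r$, by automorphisms that are the identity modulo torsion. There are finitely many such automorphisms, so that kernel is finite too.

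(4) By induction using \eqref{les}, the groups $\pi_i\Gamma_n^\Q$ are rational vector spaces for $i\geq1$. So the kernel $W_n$ of $\pi_0\Gamma_n^\Q\to\pi_0\Gamma_{n-1}^\Q$ is a finite-dimensional rational vector space.

Suppose $\pi_0\Gamma_{n-1}^\Q$ is uniquely divisible, and let $h\in\pi_0\Gamma_n^\Q$. The image of $h$ has a unique $m$th root. This root acts unipotently on $H^{n+1}\otimes\Q$ and its $m$th power fixes $\kappa$, so it fixes $\kappa$ itself. Lift it to $g\in\pi_0\Gamma_n^\Q$, and let $t$ be conjugation by $g$ on $W_n$. As in \eqref{power}, the $m$th roots of $h$ are the elements $xg$ with $x\in W_n$ and
\[(1+t+\dots+t^{m-1})x=hg^{-m}.\]
Since $t$ is unipotent, there is exactly one solution. So by induction every $\pi_0\Gamma_n^\Q$ is uniquely divisible.

Filter $V_r$ by the kernels of its maps to the groups $\pi_0\Gamma_m^\Q$. These groups are torsion-free, so a divisible subgroup of $V_r$ meets each kernel in a divisible subgroup. Its graded pieces are therefore vector subspaces of the finitely many spaces $W_m$. In a descending chain these subspaces stabilise, and hence so do the subgroups.
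\end{proof}

\section{Overall structure}\label{overall}

We now combine the previous sections. We first show when the towers of automorphism groups fail to be Mittag-Leffler, and then treat the remaining rows.

\subsection{Exotic operads}

\begin{thm}\label{notML}
Let $3\leq j\leq k$ with $j\equiv2k+1\pmod4$, and put $i=k-j$. Then the tower $\pi_i\Aut(E^{\leq r})$ is not Mittag-Leffler, and its $\limone$ is uncountable.
\end{thm}

\begin{proof}
Write $j=2l+1$, and let $c$ be the invariant of Section~\ref{invariant}. Suppose that the images in $\pi_i\Aut(E^{\leq j+1})$ are constant from some stage $r>j$ onwards.

Take $\psi$ as in Theorem~\ref{rational}. By part 2 of Theorem~\ref{clear}, a positive power of its truncation is the rationalisation of some $\varphi\in\pi_i\Aut(E^{\leq r})$. The natural map $E\to E_\Q$ induces an equivalence on $N_\Q$. So Theorem~\ref{rational} and Corollary~\ref{detect} give $c(\varphi)\neq0$.

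By assumption, the restriction of $\varphi$ to arities at most $j+1$ extends to every stage of the tower. The invariant depends only on this restriction. By Corollary~\ref{divisible}, the non-zero integer $l\cdot c(\varphi)$ is then divisible by every odd prime, which is impossible.

So the tower is not Mittag-Leffler. Its terms are countable by part 1 of Theorem~\ref{clear}, so its $\limone$ is uncountable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}, part 2]
If $k\equiv3\pmod4$ then $k\equiv2k+1\pmod4$, so we may take $j=k$ and $i=0$ in Theorem~\ref{notML}. The assertions follow from parts 1 to 3 of Theorem~\ref{reduce}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $j=k-m-1$. The conditions on $m$ say that $3\leq j<k$ and $j\equiv2k+1\pmod4$. Apply Theorem~\ref{notML} with $i=m+1$, and then part 4 of Theorem~\ref{reduce}. For $k\geq5$ we can take $j=3$ if $k$ is odd, and $j=5$ if $k$ is even.
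\end{proof}

\subsection{The remaining rows}

Here we use the calculation of rational automorphisms. Let $\mathrm{GC}_k^2$ be the complex of connected graphs all of whose vertices have valence at least two. It is graded as in Section~\ref{graphs}, and its differential is $[\mu,-]$.

\begin{description}
\item[(G3)] The homotopy classes of automorphisms of $E_\Q$ that act trivially on homology are in bijection with $H_0(\mathrm{GC}_k^2)$ \cite{FTW,FW2}.
\item[(G4)] The homology of $\mathrm{GC}_k^2$ consists of the homology of the graphs with all valences at least three, together with one class of degree $k-j$ for each cycle of length $j\equiv2k+1\pmod4$ \cite[Section 3]{Will}.
\end{description}

\begin{proof}[Proof of Theorem~\ref{A}, part 1]
For $k\leq2$ the spaces of $E_k$ are $1$-truncated. If $P$ fits row $k$, part 1 of Theorem~\ref{reduce} shows that the spaces of $P$ are $1$-truncated too. Hence $P\simeq\tau_1P\simeq E_k$.

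Let $k\geq4$ with $k\not\equiv3\pmod4$. A connected graph with first Betti number $g$ and $e$ edges has degree $kg-e$. If all its valences are at least three, then $e\leq3g-3$, so the degree is positive. No cycle class in (G4) has degree zero. Thus $H_0(\mathrm{GC}_k^2)=0$. Every element of $\lim_rV_r$ is represented by an automorphism of $E_\Q$ that is trivial on homology. So by (G3), $\lim_rV_r$ is trivial.

Fix $s$. The images of the groups $V_r$ in $V_s$ are divisible, so they stabilise by part 4 of Theorem~\ref{clear}. As $s$ varies, the stable images form a tower of surjections with trivial limit. They are therefore all trivial. So there is an $r$ for which $V_r\to V_s$ is the trivial map.

The elements of $\pi_0\Aut(E^{\leq r})$ that have degree $1$ on $E(2)$ form a subgroup of index at most two, and their rationalisations lie in $V_r$. This subgroup therefore maps into the kernel of rationalisation at stage $s$, which is finite by part 3 of Theorem~\ref{clear}. So the image of $\pi_0\Aut(E^{\leq r})$ in $\pi_0\Aut(E^{\leq s})$ is finite. The tower is thus Mittag-Leffler, and the result follows from part 3 of Theorem~\ref{reduce}.
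\end{proof}

\subsection{Adding a multiplication}

Finally we show that one further interchanging multiplication removes the difference between an exotic operad and $E_k$.

\begin{proof}[Proof of Theorem~\ref{C}]
Let $k\equiv3\pmod4$, and let $P$ fit row $k$. We first check that $P\otimes E_1$ is an operad in our sense. It has one colour, and its space of nullary operations is contractible by \cite[2.3.1.9]{HA}. Consider its algebras in spaces with the cocartesian monoidal structure. By \cite[2.4.3.9]{HA} these are the spaces with an action of its monoid of unary operations. By the same result applied to $P$ and $E_1$ in turn, the forgetful functor from these algebras to spaces is an equivalence. So that monoid is contractible, and (O2) applies.

The algebras for $P\otimes E_1$ in $n\cat{Cat}$ are the monoids in $\Alg_P(n\cat{Cat})$. Since $P$ fits row $k$, these are equivalent over $n\cat{Cat}$ to the monoids in $\Alg_{E_k}(n\cat{Cat})$. By the additivity theorem \cite[5.1.2.2]{HA}, the latter are the $E_{k+1}$-algebras. Thus $P\otimes E_1$ fits row $k+1$. Part 1 of Theorem~\ref{A} gives $P\otimes E_1\simeq E_{k+1}$, and part 2 supplies uncountably many such $P$.
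\end{proof}

\end{document}
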